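\documentclass[twocolumn,prl,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Capacity of wide two-layer neural networks with threshold or
Rectified Linear Units: bounded for trees, logarithmic for fully
connected machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of random patterns per weight that a two-layer network can
store is believed to depend qualitatively on the activation function.
As the number $K$ of hidden units grows, replica calculations give a
finite capacity for Rectified Linear Units (ReLU) and a $\sqrt{\ln K}$
divergence for threshold units, in both tree-like and fully connected
networks. Here we prove that three of these four predictions are false.
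The capacity of the tree is bounded uniformly in $K$ for a class of
activations that includes ReLU and threshold units. For threshold units
and Gaussian patterns it is below $9.54$ at large $K$, which disproves
the Monasson--Zecchina law. The capacity of the fully connected machine
on Gaussian patterns is instead of order $\ln K$ for both activations,
and attains the Mitchison--Durbin bound up to a factor of $2$ for
threshold units and $4$ for ReLU. The proofs do not use replicas.
\end{abstract}
\maketitle

The storage capacity of a neural network is the number of randomly
labeled patterns that it can fit, divided by the number of its weights.
For a single neuron it equals two~\cite{cover,gardner}, and the free
energy of non-convex single-neuron models has recently been determined
rigorously~\cite{openai,chenmourrat}. For networks with a large number
$K$ of hidden units, most of what is known still comes from the replica
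method.

For threshold units, the counting argument of Mitchison and
Durbin~\cite{md} bounds the capacity by $O(\ln K)$. In the tree
architecture the replica-symmetric (RS) estimate grows as $\sqrt K$ and
violates this bound~\cite{bhs,engel}. Monasson and Zecchina~\cite{mz}
obtained the accepted law $\frac{16}{\pi}\sqrt{\ln K}$, and the same
order of growth was found for the fully connected
machine~\cite{urbanczik,xiong}. Baldassi, Malatesta and
Zecchina~\cite{bmz} then found that the tree with Rectified Linear Units
(ReLU) has, by contrast, a finite capacity at large $K$. Zavatone-Veth
and Pehlevan~\cite{zp} attributed the contrast to the smoothness of the
activation, and the finite values have since been refined up to full
replica-symmetry breaking (RSB)~\cite{stojnicwide,amz}. Nishiyama and
Ohzeki~\cite{no} predicted a finite capacity also for the fully
connected ReLU machine ($5.504$ in RS, $3.812$ in 1RSB).

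On the rigorous side, Stojnic~\cite{stojnic} has bounded the capacity of
trees at given $K$, improving on the counting bound. To our knowledge no
bound independent of $K$ was known for threshold units. For the fully
connected machine, the known lower bounds for random patterns are of
order one~\cite{baum,kowalczyk,bubeck}. The order $\ln K$ was known to
be attained by the VC dimension~\cite{sakurai}, which allows the
patterns to be specially placed.

Here we show that, for these two activations, it is the architecture
that decides whether the capacity diverges. To leading order at large
$K$ the results are as follows.
\begin{center}
\begin{tabular}{lcc}
\hline
 & predicted & proved here\\
\hline
tree, sign & $\frac{16}{\pi}\sqrt{\ln K}$ & $<9.54$\\
tree, ReLU & finite & finite\\
fully conn., sign & $\propto\sqrt{\ln K}$ & $[\frac12,1]\times\log_2K$\\
fully conn., ReLU & finite & $[\frac14,1]\times\log_2K$\\
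\hline
\end{tabular}
\end{center}

\noindent\textit{The model}. Each hidden unit has $n$ inputs and a
weight vector $W_l\in\R^n$ of unit norm, so there are $N=nK$ weights.
There are no biases. The training set consists of $p=\alpha N$
independent patterns $\xi^\mu$ with independent uniform labels
$\sigma^\mu=\pm1$. The stability of pattern $\mu$ is
\begin{equation}
\Xi^\mu(W)=\frac{\sigma^\mu}{\sqrt K}\sum_{l=1}^K
c_l\,g(W_l\cdot\xi_l^\mu),
\label{eq:stab}
\end{equation}
and $W$ is a solution if $\Xi^\mu(W)>0$ for all $\mu$. In the
\emph{tree} the vectors $\xi_1^\mu,\dots,\xi_K^\mu\in\R^n$ are
independent. In the \emph{fully connected} machine they coincide. Their
entries are i.i.d.\ standard Gaussians, as in~\cite{amz,no,stojnic},
unless we say that they are uniform $\pm1$, as in~\cite{bmz}.
Following~\cite{bmz}, for $g=\sgn$ we take $c_l=1$ and $K$ odd, with
$\sgn0=0$. For the ReLU $g(\lambda)=\max(0,\lambda)$ we take $K$ even,
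half of the $c_l$ equal to $1$ and the others to $-1$.

``With high probability'' means with probability tending to one as
$n\to\infty$ at fixed $K$ and $\alpha$. Let $\alpha_c^-(K)$ be the
supremum of the $\alpha$ for which a solution exists with high
probability, and $\alpha_c^+(K)$ the infimum of those for which, with
high probability, none exists. If the transition is sharp, both equal
the critical capacity. The limit $K\to\infty$ is taken afterwards, as in
the replica calculations.

We call $g$ \emph{admissible} if it is the sum of a Lipschitz function
and a function of bounded variation, and if the variance of
$g(W_l\cdot\xi_l)$ is bounded away from zero uniformly in $n$ and $W_l$.
The sign and the ReLU are admissible for both pattern distributions.

\noindent\textit{Critical capacity of the tree}. Our first result holds
at every size, so it does not depend on the order of the limits.

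\begin{theorem}\label{th:tree}
Consider the tree with an admissible $g$ and Gaussian or $\pm1$
patterns. There is a constant $\alpha_0$, independent of $n$ and $K$,
such that for $p\ge\alpha_0N$ a solution exists with probability at most
$e^{-p/\alpha_0}$. This remains true if the $c_l$ are real numbers that
are learned together with $W$.
\end{theorem}

The proof, in appendix~\ref{app:tree}, is short. One hidden unit can
correlate its outputs with $p$ random signs by at most $O(\sqrt{np})$,
even if $g$ has jumps. The normalized sum in~\eqref{eq:stab} can
therefore reach at most $O(\sqrt{Knp})=O(p/\sqrt\alpha)$. It follows
that learning shifts the average of a Lipschitz function of the
stabilities by only $O(\alpha^{-1/2})$. But the hidden units of a tree
are independent, so at any fixed $W$ a finite fraction of the
stabilities is negative and of order one. At large $\alpha$ the shift is
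too small to remove them. Width-independent estimates of this kind are
standard in learning theory~\cite{margin}, and their relation to replica
calculations is discussed in~\cite{abbara}. What we add is that in a
tree they constrain storage at zero margin.

\noindent\textit{An explicit bound}. For Gaussian patterns the constant
can be expressed through the effective order parameter of~\cite{bmz},
$\Delta(q)=\E\,g(\lambda)g(\lambda')$, where $\lambda,\lambda'$ are
standard Gaussians with correlation $q$.

\begin{theorem}\label{th:explicit}
Consider the tree with an admissible $g$, Gaussian patterns, and fixed
$c_l=\pm1$ such that $\E g(\lambda)\sum_lc_l=0$. Let $\phi$ be
continuous, concave and non-increasing on $[0,1]$ and positive on
$[0,1)$, and set
\begin{equation}
\mathcal E^2=\Big[\Delta'(0)\phi(0)+\int_0^1\!\Delta''\phi\,dq\Big]
\int_0^1\frac{dq}{\phi}.
\label{eq:E}
\end{equation}
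Then
\begin{equation}
\limsup_{K\to\infty}\alpha_c^+(K)\le
\frac{2\,\mathcal E^2}{\Delta(1)-\Delta(0)}.
\label{eq:bound}
\end{equation}
For $g=\sgn$ this gives $\limsup_K\alpha_c^+(K)<9.54$.
\end{theorem}

The proof is in appendix~\ref{app:explicit}. It replaces each hidden
unit by a Gaussian field and then applies Gordon's inequality, which
Stojnic~\cite{stojnic} applied directly to the patterns. This reduces
the problem to the ground state of a spherical spin glass, and
$\mathcal E$ is the Crisanti--Sommers bound on its
energy~\cite{cs,chensen}.

The choice $\phi=1$ gives $\mathcal E^2=\Delta'(1)$. Then
\eqref{eq:bound} is the RS formula of~\cite{bmz,zp}, which equals
$2(1-1/\pi)^{-1}\simeq2.934$ for the ReLU. For that activation sharper
values are available~\cite{bmz,stojnicwide,amz}, and we do not improve
on them.

For the sign, $\Delta(q)=\frac2\pi\arcsin q$ and $\Delta'(1)=\infty$.
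Finitely many steps of RSB correspond to a piecewise linear $\phi$, and
every such choice gives $\mathcal E=\infty$: the first factor
in~\eqref{eq:E} diverges if $\phi(1)>0$, and the second diverges if
$\phi(1)=0$. Both are finite if $\phi$ vanishes as $(1-q)^{3/4}$. This
suggests that the predicted divergence comes from neglecting RSB at
overlaps arbitrarily close to one.

\noindent\textit{Critical capacity of the fully connected machine}. When
the hidden units share their inputs, their outputs can cancel. The
stabilities can then be much smaller than one, and the argument above no
longer applies. The network can use this freedom to store many more
patterns.

\begin{theorem}\label{th:full}
Consider the fully connected machine with Gaussian patterns. Let
$a=\frac12$ for the sign and $a=\frac14$ for the ReLU. There is a
constant $C$ such that, for all large $K$,
\begin{align}
\alpha_c^-(K)&\ge a\log_2K-C\ln\ln K,\label{eq:lower}\\
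\alpha_c^+(K)&\le \log_2K+C\ln\ln K.\label{eq:upper}
\end{align}
\end{theorem}

The upper bound is the counting argument of~\cite{md}. The new statement
is the lower bound, proved in appendix~\ref{app:full}. As in Baum's
construction~\cite{baum}, we use pairs of almost opposite threshold
units, which cancel outside a thin wedge. Baum fits each pair to about
$n$ prescribed patterns. We instead choose each wedge from a list of
roughly $K^n$ candidates. The $K/2$ wedges then carry about
$\frac12N\log_2K$ bits, and a second moment calculation shows that
almost all of these bits can be used to match the labels. A vanishing
fraction of the units repairs the remaining errors. The ReLU case
follows because two ReLUs can imitate one threshold unit.

In these solutions some pairs of units are far closer than others. They
therefore lie outside the ansatz of~\cite{no}, which assigns one common
overlap to all pairs of distinct units.

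Several questions remain open. We have not shown that the capacity of
the tree converges as $K\to\infty$, and we do not expect $9.54$ to be
sharp. Theorem~\ref{th:full} fixes the order of growth but not the
prefactor. Theorems~\ref{th:explicit} and~\ref{th:full} are proved for
Gaussian patterns only. Finally, our construction needs very large $K$,
gives no margin that stays positive as $K\to\infty$, and is not an
efficient algorithm. It does not bear on the results of~\cite{bmz} about
the dense and robust regions of solutions that algorithms find at lower
$\alpha$.

\onecolumngrid
\appendix

\section{Preliminaries}

We write $t_\pm=\max(\pm t,0)$, $|\cdot|$ for the Euclidean norm, $G$
for the standard Gaussian density and $H(x)=\int_x^\infty G$. The
$\epsilon_\mu$ are uniform signs, independent of everything else.
Constants $C$ may change from line to line. They may depend on $g$, but
never on $n$ or $K$.

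We use two standard comparison results. The first is symmetrization
followed by contraction~\cite{vershynin}. For i.i.d.\ examples $z^\mu$,
a family of functions $f_W$, a $1$-Lipschitz function $\ell$, and either
choice of sign,
\begin{equation}
\E\sup_W\ \pm\sum_\mu\big[\ell(f_W(z^\mu))-\E\,\ell(f_W)\big]
\le2\,\E\sup_W\sum_\mu\epsilon_\mu f_W(z^\mu).
\label{eq:contr}
\end{equation}
The second is Gordon's inequality~\cite{gordon}. Let the matrix
$\Gamma$, the vectors $\gamma,\gamma'$ and the scalar $\gamma_0$ have
independent standard Gaussian entries. If $u$ and $\nu$ range over
compact sets and $\psi$ is continuous, then
\begin{equation}
\min_u\max_\nu\big[\nu\cdot\Gamma u+\gamma_0|u||\nu|+\psi(u,\nu)\big]
\ \succeq\
\min_u\max_\nu\big[|u|\,\gamma\cdot\nu+|\nu|\,\gamma'\cdot u
+\psi(u,\nu)\big],
\label{eq:gordon}
\end{equation}
where $\succeq$ denotes stochastic domination.

\begin{lemma}\label{lem:conc}
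Let $z^1,\dots,z^p$ be independent and $U=\inf_W\sum_\mu\ell_W(z^\mu)$,
where $\ell_W\ge0$ and $\E\,\ell_W(z^\mu)^2\le s^2$ for all $W,\mu$.
Then $\mathrm{Var}\,U\le s^2p$ and
$\PP(U=0)\le\exp[-(\E U)^2/(4s^2p)]$.
\end{lemma}

\begin{proof}
Let $U^{(\mu)}$ be the value of $U$ when $z^\mu$ is replaced by an
independent copy $\tilde z^\mu$. If $W$ attains $U$ up to $\iota$, then
$U^{(\mu)}-U\le\ell_W(\tilde z^\mu)+\iota$. Averaging over the copies
only and letting $\iota\to0$ gives
$\sum_\mu\tilde\E\,(U^{(\mu)}-U)_+^2\le s^2p$. The variance bound is now
the Efron--Stein inequality. Under the same condition, Corollary~3
of~\cite{blm} applied to $-U$ gives
$\PP(U\le\E U-t)\le e^{-t^2/(4s^2p)}$ for $t>0$. Take $t=\E U$.
\end{proof}

\begin{lemma}\label{lem:unit}
Let $g$ be admissible, $p\ge n$, and
$X(w)=\sum_\mu\epsilon_\mu g(w\cdot\xi^\mu)$ for unit vectors
$w\in\R^n$. For Gaussian or $\pm1$ patterns,
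\begin{equation}
\E\sup_wX(w)^2\le Cnp.
\label{eq:global}
\end{equation}
For Gaussian patterns and $0<\theta\le1$,
\begin{equation}
\sup_{|w-w'|\le\theta}\E\big[g(w\cdot\xi)-g(w'\cdot\xi)\big]^2\le C\theta,
\qquad
\E\sup_{|w-w'|\le\theta}|X(w)-X(w')|
\le C\Big[\theta^{1/4}\sqrt{np}+n\ln\frac3\theta\Big].
\label{eq:local}
\end{equation}
\end{lemma}

\begin{proof}
Resampling $(\epsilon_\mu,\xi^\mu)$ changes $\sup|X|$ by at most
$C(1+|\xi^\mu|+|\tilde\xi^\mu|)$. By Efron--Stein its variance is at
most $Cnp$, so \eqref{eq:global} follows from
$\E\sup|X|\le C\sqrt{np}$. A function of bounded variation is a
difference of two bounded monotone functions. Each of these is a
constant plus an integral, over a bounded range of levels, of indicators
of half-lines. By the triangle inequality it suffices to treat Lipschitz
functions and indicators of half-lines, with constants independent of
the half-line.

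If $g$ is Lipschitz, the first bound in~\eqref{eq:local} is immediate.
The increment $X(w)-X(w')$ is a sum of independent symmetric terms and
has subgaussian norm at most $C\sqrt p\,|w-w'|$. Dudley's
inequality~\cite[Sec.~8.1]{vershynin} bounds its expected supremum over
$|w-w'|\le\theta$ by $C\sqrt p\int_0^\theta\sqrt{n\ln(6/u)}\,du$ for
$\theta\le2$. This gives the second bound in~\eqref{eq:local}. Taking
$\theta=2$ and using $\E|X(w)|\le C\sqrt p$ at one point gives the bound
on $\E\sup|X|$.

Now let $g$ be the indicator of a half-line with endpoint $s$. For
standard Gaussians with correlation $q$ one has
$\partial_q\PP(\lambda>s,\lambda'>s)=e^{-s^2/(1+q)}/(2\pi\sqrt{1-q^2})$.
Hence $g(w\cdot\xi)\ne g(w'\cdot\xi)$ with probability at most
$\arccos(w\cdot w')/\pi\le\theta/2$. Half-spaces have VC dimension
$n+1$. Their indicators, and differences of two indicators, therefore
have $L^2$ covering numbers at radius $u\le1$ at most $(C/u)^{Cn}$ under
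every probability measure~\cite[Thm.~8.3.18]{vershynin}. For a class
with such covering numbers, $|f|\le1$ and $\E f^2\le\theta\le1$,
Corollary~5.1 of~\cite{cck} gives
\[
\E\sup_f\Big|\sum_\mu\epsilon_\mu f(\xi^\mu)\Big|
\le C\Big[\sqrt{np\,\theta\ln(3/\theta)}+n\ln(3/\theta)\Big].
\]
Applied to differences this proves~\eqref{eq:local}. Applied to
indicators with $\theta=1$ it bounds $\E\sup|X|$ for any pattern
distribution.
\end{proof}

\section{Critical capacity of the tree}\label{app:tree}

We first check that the sign and the ReLU are admissible. The field
$\lambda=w\cdot\xi$ is symmetric and has variance one. It is nonzero
with probability at least $\frac12$; for $\pm1$ patterns this follows by
flipping an entry with nonzero weight. Thus
$\mathrm{Var}\sgn\lambda\ge\frac12$ and
$\mathrm{Var}\,\lambda_+=\frac12-\frac14(\E|\lambda|)^2\ge\frac14$.

\begin{proof}[Proof of Theorem~\ref{th:tree}]
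By rescaling we may assume $\sum_lc_l^2=K$. Let $\ell(t)=\min(t_-,1)$
and $U=\inf_{W,c}\sum_\mu\ell(\Xi^\mu)$. If a solution exists then
$U=0$.

Fix $W$ and $c$, let $f=K^{-1/2}\sum_lc_l\,g(W_l\cdot\xi_l)$, and let
$f'$ be an independent copy of $f$. In a tree, $f-f'$ is a sum of $K$
independent symmetric terms. Its second moment is bounded below by
admissibility. Its fourth moment is bounded above, because $g$ grows at
most linearly and $\sum_lc_l^4\le K^2$. Averaging over the label and
using the Paley--Zygmund inequality, we get
\[
\E\,\ell(\Xi)=\tfrac12\E\min(|f|,1)\ge\tfrac14\E\min(|f-f'|,1)\ge e_0,
\]
where $e_0>0$ does not depend on $n,K,W,c$.

Let $X_l(w)=\sum_\mu\epsilon_\mu\sigma^\mu g(w\cdot\xi^\mu_l)$. By
\eqref{eq:contr}, the Cauchy--Schwarz inequality and \eqref{eq:global},
for $p\ge N$,
\[
\E U\ge e_0p-2\,\E\sup_{W,c}\frac1{\sqrt K}\sum_lc_lX_l(W_l)
\ge e_0p-2\Big(\sum_l\E\sup_wX_l(w)^2\Big)^{1/2}
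\ge e_0p-C\sqrt{Np}.
\]
If $p/N$ exceeds a large constant, then $\E U\ge e_0p/2$.
Lemma~\ref{lem:conc} with $s=1$ gives $\PP(U=0)\le e^{-e_0^2p/16}$.
\end{proof}

\section{Explicit bound}\label{app:explicit}

We prove Theorem~\ref{th:explicit}. Subtracting $\E g(\lambda)$ from $g$
does not change the stabilities, so we assume that $g$ is centered. Its
Hermite expansion then gives $\Delta(q)=\sum_{k\ge1}g_k^2q^k$. Write
$\Delta_*=\Delta(1)$, fix $\alpha>2\mathcal E^2/\Delta_*$, and choose
$A$ so large that
\[
e_1\equiv\frac1A\Big[\sqrt{\Delta_*}\Big(\frac12-H(A)\Big)
-\frac{\mathcal E}{\sqrt{2\alpha}}\Big]>0.
\]
Let $U=\inf_W\sum_\mu\Xi^\mu(W)_-$. We show that $\E U\ge e_1p/2$ for
large $K$ and $n$. Lemma~\ref{lem:conc} with $s^2=\Delta_*$ then
proves~\eqref{eq:bound}. In this appendix constants may depend on
$\alpha$.

\subsection{Discretization}

Let $\mathcal N$ be a $\theta$-net of the unit sphere of $\R^n$ with at
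most $(3/\theta)^n$ points. Let $U_\theta$ be the minimum of
$\sum_\mu\Xi^\mu(W)_-$ over $W\in\mathcal N^K$. If $\tilde W$ is
obtained by rounding each $W_l$ to the net, then
$U_\theta-U\le\sup_W\sum_\mu|\Xi^\mu(W)-\Xi^\mu(\tilde W)|$. Given the
label, each difference is a normalized sum of $K$ independent centered
terms, so by~\eqref{eq:local} its mean absolute value is at most
$C\sqrt\theta$. Apply \eqref{eq:contr} with $\ell(t)=|t|$, and then
\eqref{eq:local} to each hidden unit:
\begin{equation}
\E U_\theta-\E U\le Cp\sqrt\theta
+C\sqrt K\Big[\theta^{1/4}\sqrt{np}+n\ln\frac3\theta\Big]
\le Cp\Big[\theta^{1/4}+\frac{\ln(3/\theta)}{\sqrt K}\Big].
\label{eq:step1}
\end{equation}

\subsection{Large $K$ limit}

We use Lindeberg's replacement method, as in~\cite{chatterjee}.
Condition on the labels and write
$\Xi^\mu(W)=K^{-1/2}\sum_lY_{\mu l}(W_l)$. The $pK$ vectors
$(Y_{\mu l}(w))_{w\in\mathcal N}$ are independent and centered, with
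covariance $\Delta(w\cdot w')$. Let $U_\theta^G$ be the value of
$U_\theta$ when they are replaced by independent Gaussian vectors with
the same mean and covariance. For $\beta\ge1$ the smooth function
\[
\Phi=-\frac1\beta\ln\sum_{W\in\mathcal N^K}
e^{-\beta\sum_\mu\ell_\beta(\Xi^\mu(W))},\qquad
\ell_\beta(t)=\frac1\beta\ln(1+e^{-\beta t}),
\]
differs from the minimum by at most $[p\ln2+N\ln(3/\theta)]/\beta$ in
both models.

Replace the vectors one at a time. At step $(\mu,l)$, let $\Phi(t)$ be
the value of $\Phi$ with $tY$ in place of $K^{-1/2}Y_{\mu l}$, where $Y$
is either the original or the Gaussian vector. Let
$\langle\cdot\rangle_t$ be the corresponding Gibbs average over $W$. The
derivatives $\Phi'(0)$ and $\Phi''(0)$ are linear and quadratic in $Y$,
with coefficients independent of $Y$. Their expectations therefore agree
for the two choices. The first three derivatives of $\ell_\beta$ are
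bounded and $|\ell_\beta'|\le1$, so for $0\le t\le1$
\[
|\Phi'''(t)|\le C_\beta\big\langle|Y(W_l)|^3\big\rangle_t
\le C_\beta\big\langle|Y(W_l)|^3e^{\beta|Y(W_l)|}\big\rangle_0\,
\big\langle e^{\beta|Y(W_l)|}\big\rangle_0 ,
\]
where Jensen's inequality was used for the normalization. The average
$\langle\cdot\rangle_0$ is independent of $Y$, and the $Y(w)$ have
uniformly Gaussian tails. By Cauchy--Schwarz the right side has
expectation at most $C_\beta$. By Taylor's formula each replacement
changes $\E\Phi$ by at most $C_\beta K^{-3/2}$. Hence
\begin{equation}
|\E U_\theta-\E U_\theta^G|\le
Cp\,\frac{\ln(3/\theta)}\beta+\frac{C_\beta\,p}{\sqrt K}.
\label{eq:step2}
\end{equation}

\subsection{Reduction to a spherical spin glass}

In the Gaussian model the vector of stabilities can be written as
$-\Gamma u(W)$, where $\Gamma$ is a standard Gaussian matrix and the
deterministic vectors $u(W)$ satisfy
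$u(W)\cdot u(W')=K^{-1}\sum_l\Delta(W_l\cdot W'_l)$. In particular
$|u(W)|^2=\Delta_*$. If $\mathcal H$ is a centered Gaussian field on
$\mathcal N$ with covariance $\Delta(w\cdot w')$, then
$\E\max_W[-\gamma'\cdot u(W)]=\sqrt K\,\E\max_{\mathcal N}\mathcal H$.
Taking the positive part of the maximum on the left adds at most
$\sqrt{\Delta_*}$ to its mean.

Let $\nu$ range over $\{\nu\in[0,A]^p:|\nu|^2\le p/2\}$. On this set
$\nu\cdot\Gamma u(W)\le A\sum_\mu\Xi^\mu(W)_-$. Taking expectations
in~\eqref{eq:gordon} with $\psi=0$ gives
\begin{equation}
A\,\E U_\theta^G\ge\sqrt{\Delta_*}\;\E\max_\nu\gamma\cdot\nu
-\sqrt{\frac{pK}2}\;\E\max_{\mathcal N}\mathcal H-C\sqrt p .
\label{eq:step3}
\end{equation}
The choice $\nu_\mu=\min((\gamma_\mu)_+,A)$ is allowed with high
probability, because $\E\nu_\mu^2<\frac12$. It has
$\E\gamma_\mu\nu_\mu=\frac12-H(A)$. Since $\nu=0$ is always allowed,
$\E\max_\nu\gamma\cdot\nu\ge p\,[\frac12-H(A)-o(1)]$.

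For the second term we use Theorem~1 of Chen and Sen~\cite{chensen},
which implies the following. Let $\zeta(q)=\sum_{k=2}^{k_0}g_k^2q^k$,
let $\mathcal H_\zeta$ be the centered Gaussian field on the unit sphere
with covariance $\zeta(w\cdot w')$, and let $w_0$ be a unit vector. For
every $\phi$ as in Theorem~\ref{th:explicit} with $\phi(1)>0$,
\begin{equation}
\lim_{n\to\infty}\frac1{\sqrt n}\,
\E\max_{|w|=1}\big[\mathcal H_\zeta(w)+g_1\sqrt n\,w_0\cdot w\big]
\le\frac12\Big[g_1^2\phi(0)+\int_0^1\zeta''\phi\,dq
+\int_0^1\frac{dq}\phi\Big].
\label{eq:cs}
\end{equation}
(In their notation $\phi(q)=L-\int_0^q\alpha(s)ds$ and $h=g_1$.) The
case $\phi(1)=0$ follows by adding a constant to $\phi$ and sending it
to zero. Since $\zeta''\le\Delta''$ and $g_1^2=\Delta'(0)$, optimizing
over multiples of $\phi$ bounds the limit by $\mathcal E$.

Split $\mathcal H$ into independent parts of degrees $k=1$,
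$2\le k\le k_0$ and $k>k_0$. The first is $g_1\gamma''\cdot w$ with
$\gamma''$ a standard Gaussian vector. By rotation invariance and
$\E\big||\gamma''|-\sqrt n\big|\le C$, it can be replaced by the linear
term in~\eqref{eq:cs}. The expected maximum of the third part over
$\mathcal N$ is at most $[2n\ln(3/\theta)\sum_{k>k_0}g_k^2]^{1/2}$.
Letting $n\to\infty$ and then $k_0\to\infty$ gives
$\E\max_{\mathcal N}\mathcal H\le(\mathcal E+o(1))\sqrt n$ at fixed
$\theta$.

Thus \eqref{eq:step3} gives $\E U_\theta^G\ge(e_1-o(1))p$. In
\eqref{eq:step1} and \eqref{eq:step2} choose $\theta$ small, then
$\beta$ large, then $K$ large. This yields $\E U\ge e_1p/2$ for large
$n$ and proves~\eqref{eq:bound}.

\subsection{Sign activation}

Here $\Delta_*=1$ and $\Delta'(q)=\frac2\pi(1-q^2)^{-1/2}$. Take
$\phi(q)=[\min(\frac13,1-q)]^{3/4}$, for which
$\int_0^1dq/\phi=6\cdot3^{-1/4}$. Since $\Delta'\phi\to0$ as $q\to1$,
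integration by parts and the substitution $1-q=u^4/3$ give
\[
\Delta'(0)\phi(0)+\int_0^1\Delta''\phi\,dq
=\frac3{2\pi}\int_{2/3}^1\frac{dq}{(1-q)^{3/4}(1+q)^{1/2}}
=\frac{6\cdot3^{-1/4}}{\pi\sqrt2}\int_0^1\frac{du}{\sqrt{1-u^4/6}}.
\]
By convexity the last integrand is at most $1+(\sqrt{6/5}-1)u^4$.
Therefore
\[
2\mathcal E^2\le\frac{12\sqrt6}\pi\cdot\frac{4+\sqrt{6/5}}5<9.54,
\]
which completes the proof of Theorem~\ref{th:explicit}.\qed

\section{Critical capacity of the fully connected machine}
\label{app:full}

We prove Theorem~\ref{th:full}, starting with the lower bound for the
sign. Throughout, $K$ is larger than an absolute constant and is fixed
as $n\to\infty$.

\subsection{Construction}

The vectors $z^\mu=\sigma^\mu\xi^\mu$ are i.i.d.\ standard Gaussian, and
we need $\sum_l\sgn(W_l\cdot z^\mu)>0$ for all $\mu$. The norms of the
$W_l$ do not matter. Set
\[
\tau=(\ln K)^{-6},\quad T=\tau^{-2},\quad\kappa=\tau^6,\quad
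\delta=\frac{\tau^{-10}}K,\quad
J=\Big\lceil\frac K{\ln K}\Big\rceil,\quad L=\frac{K-1}2-J.
\]
The network has one base unit, $L$ main pairs and $J$ repair pairs.
Split the coordinates as $z=(z_0,z_1,\dots,z_L,x,y)$ with $x\in\R^m$ and
$y\in\R^{m'}$, where $m'=\lfloor n/\ln K\rfloor$ and $m=n-m'-L-1$.

Let $\mathcal C$ be a maximal $\delta$-separated subset of the ball of
radius $\kappa$ in $\R^m$. Comparing volumes gives
$|\mathcal C|\ge(\kappa/\delta)^m=(K\tau^{16})^m$. We show that a
solution exists with high probability whenever
\begin{equation}
p\le Lm\log_2(K\tau^{16}).
\label{eq:load}
\end{equation}
This gives \eqref{eq:lower} with $a=\frac12$. Note that \eqref{eq:load}
implies $2^{p/L}\le|\mathcal C|$ and $p\le nK\ln K$.

Let $h=(\arctan T)/L$. For $j=1,\dots,L$ put $t_j=\tan(jh)$ and
$\omega_j=h(1+t_j^2)\ln2$, so that $\omega_j\le C\tau^{-4}/K$. For
$V=(v_1,\dots,v_L)\in\mathcal C^L$ and $b\in\R$ define
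\begin{equation}
F_V(z;b)=\sgn z_0+\sum_{j=1}^L
\big[\sgn(\omega_jb+a_j)+\sgn(\omega_jb-a_j)\big],\qquad
a_j=z_j+t_jz_0+v_j\cdot x.
\label{eq:F}
\end{equation}
Pair $j$ is \emph{active} if $|a_j|<\omega_j|b|$. Apart from ties, it
contributes $2\sgn b$ when active and $0$ otherwise. Its contribution is
non-decreasing in $b$ and non-negative for $b\ge0$.

If $b$ is a linear function of $z$, then $F_V$ is the output of $2L+1$
threshold units. We first analyze the auxiliary value $b_0=-z_0-\kappa$,
for which ties have probability zero, and replace it by a linear
function in section~\ref{sec:repair}. Let $M_V(z)$ be the number of
active pairs at $b=b_0$. Let the \emph{deficit} $D_V(z)$ be the least
integer $k\ge0$ with $F_V(z;b_0)+2k>0$. Then $D_V\le M_V+1$.

Call $z$ \emph{regular} if $\tau\le|z_0|\le\tau^{-1/2}$. For such $z$ we
have $F_V(z;b_0)=(1-2M_V)\sgn z_0$. Hence $D_V=0$ means $M_V=0$ if
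$z_0>0$, and $M_V\ge1$ if $z_0<0$.

\subsection{Probabilities for one pattern}

Given $z_0$ and $x$, the pairs are active independently, because each
has its own coordinate $z_j$. We compare their probabilities $r_j$ with
quantities $\pi_j$ that depend only on $z_0$:
\[
r_j=\int_{|u|<\omega_j|b_0|}G(u-t_jz_0-v_j\cdot x)\,du,\qquad
\pi_j(z_0)=2\omega_j|z_0|\,G(t_jz_0).
\]
Since $G$ and $|G'|$ are at most one,
$|r_j-\pi_j|\le2\omega_j[\kappa+|b_0|(\omega_j|b_0|+|v_j\cdot x|)]$.
With $\|\cdot\|_4$ the $L^4$ norm over $x$, this gives
\begin{equation}
\sum_j\|r_j-\pi_j\|_4\le C\tau^2(1+z_0^2).
\label{eq:rpi}
\end{equation}
Next, $\sum_j\pi_j/(2\ln2)$ is a Riemann sum with mesh $h$ for the
function $\psi\mapsto|z_0|(1+\tan^2\psi)\,G(z_0\tan\psi)$ on
$[0,\arctan T]$. Its integral is $\frac12-H(T|z_0|)$. It is a product of
two monotone functions, so its total variation is at most
$2|z_0|(1+T^2)$. Therefore
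\begin{equation}
\sum_j\pi_j=\big[1-2H(T|z_0|)\big]\ln2+O\big(\tau^2(1+z_0^2)\big).
\label{eq:sumpi}
\end{equation}
A sum of independent Bernoulli variables with total mean $r$ has fourth
moment at most $C(1+r^4)$. So \eqref{eq:rpi} and \eqref{eq:sumpi} give,
for every $V$,
\begin{equation}
\E[D_V^4\,|\,z_0]\le C(1+\tau^2z_0^2)^4.
\label{eq:fourth}
\end{equation}

Now fix a regular $z_0$. The right side of~\eqref{eq:rpi} is $O(\tau)$,
$\sum_j\pi_j=\ln2+O(\tau)$ and $\sum_j\pi_j^2=O(\tau)$. Take two
configurations $V,V'$ and let $S=\{j:v_j=v_j'\}$. Given $x$, the events
``pair $j$ is active for $V$ or for $V'$'' are independent. Their
probability is $r_j$ for $j\in S$ and $r_j+r_j'-o_j$ for $j\notin S$,
where $o_j$ is the probability of being active for both. We have
$o_j\le2\omega_j|b_0|$, and $o_j=0$ unless
$|(v_j-v'_j)\cdot x|<2\omega_j|b_0|$. Since $|v_j-v_j'|\ge\delta$,
\[
\sum_{j\notin S}\E_x\,o_j\le\frac C\delta\sum_j\omega_j^2b_0^2\le C\tau.
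\]
For $u_j\in[0,1]$ and $w_j\ge0$, telescoping gives
$|\prod_j(1-u_j)-e^{-\sum_jw_j}|\le\sum_j(|u_j-w_j|+w_j^2)$. Using this
with $w_j=\pi_j$ or $2\pi_j$ and averaging over $x$, we find
\begin{equation}
\PP(M_V=0\,|\,z_0)=\tfrac12+O(\tau),\qquad
\PP(M_V=M_{V'}=0\,|\,z_0)=\tfrac14\,e^{\sum_{j\in S}\pi_j(z_0)}+O(\tau),
\label{eq:two}
\end{equation}
uniformly in $V,V'$ and regular $z_0$. By inclusion--exclusion the same
formulas hold for the events $M_V\ge1$ and $M_V,M_{V'}\ge1$. They
therefore hold with $D$ in place of $M$, for either sign of $z_0$.

\subsection{Second moment}

A Gaussian integral gives
$\E\,\pi_j(z_0)=2\omega_j/[\pi(1+t_j^2)]=(2h/\pi)\ln2<(\ln2)/L$. Also, a
pattern is irregular with probability $O(\tau)$. By the law of large
numbers, with high probability,
\begin{equation}
\max_j\sum_\mu\pi_j(z_0^\mu)\le\frac{p\ln2}L,\qquad
\sum_{\mu\ \mathrm{irregular}}\big[1+\tau^2(z_0^\mu)^2\big]^4\le C\tau p,
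\qquad
\sum_{\mu:\,|z_0^\mu|>\ln K}(z_0^\mu)^2\le\frac nK.
\label{eq:lln}
\end{equation}
From now on we condition on values $(z_0^\mu)$ that
satisfy~\eqref{eq:lln}. The patterns remain independent.

Let $p'$ be the number of regular patterns, and let $Z$ count the
$V\in\mathcal C^L$ with zero deficit on all of them. By \eqref{eq:two}
and the first bound in~\eqref{eq:lln},
\[
\E Z\ge|\mathcal C|^L2^{-p'}e^{-C\tau p},\qquad
\E Z^2\le4^{-p'}e^{C\tau p}\sum_{V,V'}2^{p|S|/L}
\le4^{-p'}e^{C\tau p}\,|\mathcal C|^L\big(|\mathcal C|+2^{p/L}\big)^L.
\]
Since $2^{p/L}\le|\mathcal C|$, we obtain
$\PP(Z>0)\ge(\E Z)^2/\E Z^2\ge2^{-L}e^{-C\tau p}$.

This probability is small, but it can be combined with concentration, as
in Frieze's argument for random graphs~\cite{frieze}. Let
$U=\min_V\sum_{\mu\ \mathrm{regular}}D_V(z^\mu)^2$, so that $U=0$
exactly when $Z>0$. By~\eqref{eq:fourth}, Lemma~\ref{lem:conc} applies
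with $s^2=C$. It gives $(\E U)^2\le Cp(\tau p+L)$ and
$\mathrm{Var}\,U\le Cp$. Hence $U\le C\sqrt\tau\,p$ with high
probability.

Let $V$ be the first minimizer in a fixed ordering of $\mathcal C^L$,
and put $D_\mu=D_V(z^\mu)$. The irregular patterns are independent of
$V$. By \eqref{eq:fourth} and \eqref{eq:lln}, the sum of their $D_\mu^2$
has mean and variance at most $C\tau p$ given $V$. Thus, with high
probability,
\begin{equation}
\sum_{\mu=1}^pD_\mu^2\le C\sqrt\tau\,p\le\frac{CnK}{(\ln K)^2}\le J(n-1).
\label{eq:deficit}
\end{equation}

\subsection{Repair of the remaining errors}\label{sec:repair}

We first remove the large deficits, using the coordinates $y$, which
have played no role so far. Let $B=\{\mu:D_\mu>J\}$.
By~\eqref{eq:deficit}, $|B|\le n/J$. Set $\eta_\mu=|z_0^\mu|$ for
$\mu\in B$ and $\eta_\mu=-\kappa$ otherwise. We claim that with high
probability some $d\in\R^{m'}$ satisfies
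\begin{equation}
d\cdot y^\mu>\eta_\mu\quad\text{for all }\mu.
\label{eq:d}
\end{equation}
The $y^\mu$ are independent of $\eta$, so we treat $\eta$ as fixed. Let
$R=\kappa/\ln K$ and
\[
Q=\min_{u\ge0,\,|u|=1}\ \max_{|d|=R}\ \sum_\mu u_\mu(d\cdot y^\mu-\eta_\mu).
\]
By~\eqref{eq:gordon},
$Q+R\gamma_0\succeq R|\gamma|-|(\eta-R\gamma')_+|$, with
$\gamma\in\R^{m'}$ and $\gamma'\in\R^p$. The last bound
in~\eqref{eq:lln} and the inequality
$\E(\gamma_0-t)_+^2\le e^{-t^2/2}$ for $t\ge0$ give
\[
\E|(\eta-R\gamma')_+|^2\le\frac nJ\big[(\ln K)^2+R^2\big]+\frac nK
+R^2p\,e^{-(\ln K)^2/2}\le\frac{R^2m'}4.
\]
The last step holds for large $K$ because $R^2m'/n$ is of the order of a
fixed power of $1/\ln K$. By Gaussian concentration,
$R|\gamma|-|(\eta-R\gamma')_+|\ge R\sqrt{m'}/3$ with high probability,
so $Q>0$ with high probability. The sign of $Q$ does not change if $u$
ranges over the simplex and $d$ over the ball $|d|\le R$. The minimax
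theorem then gives~\eqref{eq:d}.

Now take $b=-z_0+d\cdot y$ in~\eqref{eq:F}, which is linear in $z$. The
set of $d$ satisfying~\eqref{eq:d} is open, so we can also require that
no hidden field vanishes on any pattern. For $\mu\notin B$ we have
$b>b_0$, so by monotonicity the new deficit is at most $D_\mu$. For
$\mu\in B$ we have $b>0$, so $F_V\ge-1$ and the new deficit is at most
one. The new deficits $k_\mu$ therefore satisfy $k_\mu\le J$ and
$\sum_\mu k_\mu\le J(n-1)$.

The last step is a version of Baum's construction~\cite{baum}. List each
index $\mu$ exactly $k_\mu$ times in a row, and deal the list cyclically
into $J$ sets. Each set $I$ has at most $n-1$ elements, and $\mu$ lies
in exactly $k_\mu$ of the sets. Almost surely any $n$ patterns are
linearly independent. So for each $I$ there is a vector $w$ with
$w\cdot z^\mu=0$ exactly for $\mu\in I$, and a vector $u$ with
$u\cdot z^\mu=1$ for $\mu\in I$. For small $t>0$, the two units with
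weights $tu+w$ and $tu-w$ contribute $2$ on $I$ and $0$ on all other
patterns. After adding these $J$ pairs, the output is positive on every
pattern. The network has $1+2L+2J=K$ units, and none of its hidden
fields vanishes on a pattern. This proves~\eqref{eq:lower} for the sign.

\subsection{ReLU activation}

We use differences of nearby ReLUs, as in~\cite{bubeck}. Given an even
$K$, let $K'$ be the odd integer with $2K'+4\in\{K,K-2\}$. Write
$\xi=(\xi',\xi_*)$, where $\xi_*$ is the last coordinate. The labels
$\sigma^\mu\sgn\xi_*^\mu$ are uniform and independent of the
$\xi'^\mu$. Suppose that the construction above stores these labels on
the patterns $\xi'^\mu$ with unit vectors $w_1,\dots,w_{K'}$. No hidden
field vanishes, so for small $s>0$ we have on every pattern
\[
\big(\sqrt{1-s^2}\,w_l\cdot\xi'+s\xi_*\big)_+
-\big(\sqrt{1-s^2}\,w_l\cdot\xi'-s\xi_*\big)_+
=s\xi_*\big[1+\sgn(w_l\cdot\xi')\big].
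\]
If $sK'\le2$, there are unit vectors $u,u'$ with
$(u+u')\cdot\xi=-sK'\xi_*$. Since
$u\cdot\xi=(u\cdot\xi)_+-(-u\cdot\xi)_+$, four more ReLUs produce this
linear term. If two units remain, give them equal weights and opposite
$c_l$.

All weight vectors have unit norm, and half of the $c_l$ equal $+1$. The
total output is $s\xi_*\sum_l\sgn(w_l\cdot\xi')$, whose sign on pattern
$\mu$ is $\sigma^\mu$. Hence
$\alpha_{c,\mathrm{ReLU}}^-(K)\ge(K'/K)\,\alpha_{c,\sgn}^-(K')$, which
gives \eqref{eq:lower} with $a=\frac14$.

\subsection{Upper bound}

We recall the counting argument~\cite{cover,md}. For $p\ge k$, a family
of $p$ linear forms on $\R^k$ takes at most
$\sum_{i\le k}2^i\binom pi\le(2ep/k)^k$ sign vectors in $\{-1,0,1\}^p$.
The signs of all hidden fields on all patterns can thus be chosen in at
most $(2e\alpha K)^N$ ways. For threshold units they determine the
outputs. For ReLUs they make the outputs linear forms in the $N$
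weights, which leaves at most $(2e\alpha)^N$ possibilities. The labels
are uniform, so for $\alpha\ge1$ a solution exists with probability at
most $(4e^2\alpha^2K\,2^{-\alpha})^N$. This tends to zero for
$\alpha=\log_2K+C\ln\ln K$ with $C$ large, which
proves~\eqref{eq:upper} and completes the proof of
Theorem~\ref{th:full}.\qed

\end{document}
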